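\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Transport Twistor Space and the Parallel Postulate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a complete Riemannian plane without conjugate points, any two points lie on a unique geodesic. Burns and Knieper asked whether such a plane must be flat if it also satisfies Euclid's parallel axiom. This article shows that it must, with no assumption on curvature or area growth. It is enough that the axiom holds at a single point, or that almost every two geodesics meet. The proof uses a variational construction of holomorphic curves in transport twistor space, modelled on the Euclidean blow-down map, and a Liouville theorem for their periods.
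\end{abstract}

\section{Introduction}

The parallel axiom distinguishes the Euclidean plane from the hyperbolic one. As it refers only to the incidence of points and geodesics, it makes sense for metrics of variable curvature as well, and one may ask whether it still singles out the flat metric. We answer this question affirmatively.

Our starting point is the idea of Bohr, Monard and Paternain \cite{BMP26} to carry the explicit blow-down map of Euclidean transport twistor space over to other metrics, and so to gain control over the degeneracy of the complex structure. Their maps are obtained by perturbation on compact disks. Since nothing is known about our metric near infinity, we construct the level curves instead, by minimising a convex energy. The parallel axiom forces the minimal energy to be the Euclidean one, and this determines the sign of the curvature.

\subsection{Planes without conjugate points}

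Throughout, $g$ is a smooth complete Riemannian metric without conjugate points on $M\cong\R^2$, and $K$ is its curvature. A \emph{line} is a complete unparametrised geodesic. Lines are minimising, and two distinct lines meet at most once.

\begin{Definition}
The \emph{parallel axiom holds at $o\in M$} if for every line $\gamma$ not containing $o$ there is exactly one line through $o$ that is disjoint from $\gamma$.
\end{Definition}

Hopf \cite{Hop48} proved that $2$-tori without conjugate points are flat, and Green and Gulliver \cite{GG85} proved the same for planes that are Euclidean outside a compact set. Burns and Knieper \cite{BK91} obtained flatness from a strong, metric form of the parallel axiom, in which the distance between parallels is uniformly controlled. The question whether the axiom itself suffices goes back to their article; see also the problem list \cite{BM21}. Bangert and Emmerich \cite{BE13} showed that a non-flat plane without conjugate points has strictly larger asymptotic area growth than the Euclidean one. Ge, Guijarro and Sol\'orzano \cite{GGS} answered the question for planes that admit total curvature. To our knowledge this is the closest earlier result, and the general case has remained open.

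\subsection{Transport twistor space}\label{s_twistor}

In isothermal coordinates, $g={\rm e}^{2\sigma}|\dd z|^2$, transport twistor space \cite{BP23,BMP26} is $Z=\{(z,\mu)\mid|\mu|\le1\}$, with the involutive structure spanned by $\partial_{\bar\mu}$ and
\[
\mu^2\partial_z+\partial_{\bar z}+(\mu^2\partial_z\sigma-\partial_{\bar z}\sigma)(\bar\mu\partial_{\bar\mu}-\mu\partial_\mu).
\]
This is a complex structure for $|\mu|<1$, and it degenerates to the geodesic flow on $SM=\{|\mu|=1\}$.

\subsubsection{Holomorphic sections}
A point with $\mu\ne0$ determines the complex covector
\[
p+\ii q=\tfrac12{\rm e}^{\sigma}(\mu^{-1}\dd z+\mu\,\dd\bar z),\qquad p\perp q,\quad |p|^2=1+|q|^2 .
\]
A direct computation shows that a section $\mu=\mu(z)$ with $0<|\mu|<1$ is a holomorphic curve if and only if $p+\ii q$ is closed. We have $p=-\star\nabla_q\, j(|q|)$, where
\begin{equation}\label{def_j}
j(t)=\int_0^t\sqrt{1+s^2}\,\dd s .
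\end{equation}
Holomorphic sections thus correspond to nowhere vanishing closed forms $q$ that are critical for $\int j(|q|)\,\dd A$. The Hessian of $j(|q|)$ has determinant $1$ for $q\neq0$. The circle $|\mu|=1$ collapses to $q=0$, where the Monge--Amp\`ere measure of $j(|q|)$ has an atom of mass $\pi$. In this way the degeneracy of $Z$ becomes a mass, which can be counted by integral geometry.

\subsubsection{The Euclidean $\beta$-map}
For the flat metric, the blow-down map of \cite{BMP26} is $\beta(z,\mu)=(z-\mu^2\bar z,\mu)$. The quotient $\zeta=\ii\beta_1/(2\beta_2)$ is the complexified angular momentum, and its non-real level curves are the sections
\[
p+\ii q=\zeta\,\dd\theta\pm\sqrt{1-\zeta^2/r^2}\,\dd r
\]
over the punctured plane. These are the curves that we seek, in a weak form, for a general metric.

\subsection{Main theorems}

\begin{Theorem}[rigidity of the parallel axiom]\label{thm_main}
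Let $(M,g)$ be a complete Riemannian plane without conjugate points. The following are equivalent:
\begin{enumerate}[label=\rm(\roman*)]\itemsep=0pt
\item $(M,g)$ is isometric to the Euclidean plane;
\item the parallel axiom holds at every point;
\item the parallel axiom holds at one point;
\item almost every pair of lines, with respect to Liouville measure, has a common point.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{cor_main}
If $(M,g)$ is not flat, then for every $o\in M$ there is a line that has a continuum of parallels through $o$.
\end{Corollary}

Most of the article is devoted to the following step.

\begin{Theorem}\label{thm_sign}
If the parallel axiom holds at $o$, then $K(o)\le0$.
\end{Theorem}

\subsubsection{Strategy for the proof of Theorem~\ref{thm_sign}}
We close up a large disk around $o$ to a projective plane in which the lines close up as well. On its double cover we minimise the energy among closed forms with a singularity of strength $\zeta$ over $o$. We then let the disk grow and compare the minimal energy, as a function of $\zeta\in\C$, with its Euclidean value. The difference is superharmonic, because all of the mass created by the degeneracy of $Z$ is found at real $\zeta$. It is subharmonic because, under the parallel axiom, no part of the cup product is lost at infinity. It is also at most $C|\zeta|^3$, and so it vanishes by Liouville's theorem. However, if $K(o)>0$, it is negative near small real $\zeta\ne0$.

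Several ingredients have a history. Complexifying a projective plane of closed geodesics is the method of LeBrun and Mason \cite{LM02}; see \cite{BP26} for a recent use of blow-downs in this spirit. The integrand \eqref{def_j} was studied by Magnanini and Talenti \cite{MT03} for the complex eikonal equation. The link between a constant Hessian determinant and holomorphic curves is familiar from Kenyon and Okounkov \cite{KO07}. Building lengths from measures on lines is due to Busemann \cite{Bus76}, and our count of masses resembles the volume comparisons for tori in \cite{BI95}. The existence theorems of \cite{BMP26} are not needed.

\subsection{Structure of the article}
Section~\ref{s_prelim} contains the integral geometry and compares the forms of the parallel axiom. Section~\ref{s_tori} treats minimal energies on tori, and Section~\ref{s_euclid} the Euclidean model. Sections~\ref{s_upper} and~\ref{s_lower} bound the Laplacian of the minimal energy from above and from below. The proofs of the main theorems are completed in Section~\ref{s_proofs}.

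\section{Preliminaries}\label{s_prelim}

\subsection{Lines and Liouville measure}
We normalise the Liouville measure $\lambda$ on the space of lines so that Santal\'o's formula reads
\begin{equation}\label{santalo}
\int\!\!\int_\gamma\phi(\dot\gamma)\,\dd\tau\,\dd\lambda(\gamma)=\frac14\int_M\int_{S_yM}\phi\,\dd v\,\dd A(y)
\end{equation}
for even $\phi\ge0$ on $SM$. Crofton's formula then says that the length of a curve is the integral of its number of intersections with lines \cite{San76}. Let $m\ge0$ be a function of lines, viewed also as a function on $SM$. Applying Crofton's formula with weight $m$ to a line, and then \eqref{santalo}, gives
\begin{equation}\label{crossing}
\frac1{16}\int_M\iint|v\wedge v'|\,m(v)m(v')\,\dd v\,\dd v'\,\dd A=\iint\#(\gamma\cap\gamma')\,m(\gamma)m(\gamma')\,\dd\lambda\,\dd\lambda .
\end{equation}

Fix $o\in M$ and write $g=\dd r^2+J^2\dd\theta^2$ in polar coordinates. Put $B_s=\{r<s\}$, $R_\xi=\{\theta=\xi\}$ and $\vartheta=\dd\theta/2\pi$. A line $\gamma$ that misses $o$ is a polar graph over an open interval of length $\Theta(\gamma)\le\pi$, with $r\to\infty$ at both endpoints. We orient it by increasing $\theta$ and call the upper endpoint $\xi(\gamma)\in\R/2\pi\mathbb Z$ its \emph{end}. The parallel axiom holds at $o$ if and only if $\Theta\equiv\pi$.

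The \emph{excess} of an oriented curve of unit speed is $\int(1-\dot r)\,\dd\tau$. By Crofton's formula, the excess of the segment from $y$ to $y'$ is
\begin{equation}\label{excess}
r(y)+d(y,y')-r(y')=2\lambda\{\gamma\mid\gamma\text{ meets }[o,y]\text{ and misses }[o,y']\}.
\end{equation}

\subsection{Almost radial segments}
Call a $1$-form on $\{r>1\}$ \emph{tame} if it is a sum $q'+q''$ with $|q'|\in L^1$, $|q''|\in L^3$ and $q''(\partial_r)\in L^{3/2}$.

\begin{Lemma}\label{lem_J}
We have $\int_{r>1}J^{-3}\,\dd A<\infty$. In particular, $\dd\theta$ is tame.
\end{Lemma}

\begin{proof}
Along the line containing $R_\theta$, let $\tilde J$ solve the Jacobi equation with $\tilde J(-1)=0$ and $\tilde J'(-1)=1$. Then $\tilde J>0$ for $r>-1$ and $(\tilde J/J)'=-\tilde J(0)/J^2$. Hence $\int_1^\infty J^{-2}\,\dd r\le\tilde J(1)/(\tilde J(0)J(1))$, which is bounded in $\theta$.
\end{proof}

An \emph{$(E,s)$-beam} is a set $G$ of lines with $\lambda(G)=1$, together with a measurable choice of segments or rays $I_\gamma\subset\gamma$ that start in $\{r\ge s\}$ and have excess at most $E$. Either orientation is allowed.

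\begin{Lemma}\label{lem_beam}
Let $q$ be tame and $E>0$. Then $\int_G\int_{I_\gamma}|q(\dot\gamma)|\,\dd\tau\,\dd\lambda\to0$ as $s\to\infty$, uniformly over all $(E,s)$-beams.
\end{Lemma}

\begin{proof}
Let $\alpha(y)$ be the measure of the set $G_y\subset S_yM$ of vectors tangent to lines of $G$. We have $\alpha^3\le C\iint_{G_y\times G_y}|v\wedge v'|$, so $\|\alpha\|_{L^3}\le C$ by \eqref{crossing}. By \eqref{santalo} and H\"older's inequality, every $\phi\geq0$ on $M$ satisfies
\[
\int_G\int_\gamma\phi\,\dd\tau\,\dd\lambda=\frac14\int_M\alpha\phi\,\dd A\le C\min(\|\phi\|_{L^1},\|\phi\|_{L^{3/2}}).
\]
If $\psi$ is the angle between $I_\gamma$ and $\partial_r$, then $\int_{I_\gamma}\sin^2\psi\,\dd\tau\le2E$ and $|q(\dot\gamma)|\le|q'|+|q''(\partial_r)|+|q''||\sin\psi|$. Using the Cauchy--Schwarz inequality on the last term, we bound the integral in question by
\[
C\bigl(\|q'\|_{L^1}+\|q''(\partial_r)\|_{L^{3/2}}+E^{1/2}\|q''\|_{L^3}\bigr).
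\]
The norms may be taken over $\{r\ge s-E\}$, which contains all $I_\gamma$.
\end{proof}

\begin{Lemma}\label{lem_infinite}
Let $R$, $R'$ be distinct rays issuing from the same point. The set $H$ of lines that meet $R$ and miss $R'$ has infinite measure. In particular, the lines whose end lies in a given open interval have infinite measure.
\end{Lemma}

\begin{proof}
Take the common point as $o$. For opposite rays the claim follows from Crofton's formula, so let their angle be $\theta_0\in(0,\pi)$, and suppose that $h=\lambda(H)<\infty$. Let $n(s,s')$ be the measure of the lines that meet $R[0,s]$ and miss $R'[0,s']$. This increases in $s$ and decreases in $s'$. By \eqref{excess}, it is continuous and at least $s-s'$.

Given $s_0$, choose $s'$ with $n(s_0,s')\le h+1$ and then $s>s_0$ with $n(s,s')=2h+2$. The lines that meet both $R(s_0,s]$ and $R'(s',\infty)$ have measure at least $1$. By \eqref{excess} and monotonicity, their segments from $R$ to $R'$ have excess at most $4h+4$. For every $s_0$ we thus obtain a $(4h+4,s_0)$-beam along which $\theta$ varies by $\theta_0$. This contradicts Lemma~\ref{lem_beam} for $q=\dd\theta$.

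Finally, if $\xi_0<\xi_1<\xi_0+\pi$, a line that meets $R_{\xi_0}$ and misses $R_{\xi_1}$ has its end in $(\xi_0,\xi_1]$.
\end{proof}

\subsection{Forms of the parallel axiom}

\begin{Proposition}\label{prop_axiom}\leavevmode
\begin{enumerate}[label=\rm(\roman*)]\itemsep=0pt
\item If almost every pair of lines meets, then the parallel axiom holds at $o$.
\item If the parallel axiom holds at $o$, then it holds at every point, and $\lambda\{\gamma\mid\xi(\gamma)=\xi\}=0$ for every $\xi$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(i) Let $\gamma$ be a graph over $(\xi_0,\xi_1)$ with $\xi_1-\xi_0<\pi$. The lines that miss $o$ and meet both $R_{\xi_0+\pi}$ and $R_{\xi_1+\pi}$ form a non-empty open set, and they miss $\gamma$. By Fubini's theorem, $\Theta=\pi$ almost everywhere. Suppose that such a $\gamma$ exists nevertheless, and fix $y\in\gamma$. Almost every line with end in $(\xi_1,\xi_0+\pi)$ is a graph over an interval containing $[\xi_0,\xi_1]$. It lies below $\gamma$ near both endpoints, hence everywhere, and so it meets $[o,y]$. These lines therefore have finite measure, contrary to Lemma~\ref{lem_infinite}.

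(ii) Suppose that two lines through $y$ have the same end $\xi$. Their forward rays $R$, $R'$ from $y$ are graphs over $[\theta(y),\xi)$, say with $R$ below $R'$. A line that meets $R$ and misses $R'$ goes to infinity between these graphs. It thus has end $\xi$ and is a graph over $(\xi-\pi,\xi)$. As it crosses $R$ from below, it meets $[o,y]$. This again contradicts Lemma~\ref{lem_infinite}. Hence each point of $R_{\xi-\pi/2}$ lies on at most one line with end $\xi$, and these lines form a null set.

Define the direction of a line as its end modulo $\pi$, or as its polar angle if it contains $o$. Since $\Theta\equiv\pi$, lines with different directions meet, by the intermediate value theorem. By the above, each point lies on at most one line of a given direction. So parallels are unique at every point. They always exist, since $\Theta\le\pi$ for every base point.
\end{proof}

Suppose that the axiom holds at $o$. Three lines with ends close to $0$, $2\pi/3$ and $4\pi/3$ then bound a convex triangle around $o$. The lines meeting a given ball have finite measure, so Lemma~\ref{lem_infinite} yields the following.

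\begin{Lemma}\label{lem_triangles}
Let the parallel axiom hold at $o$ and let $N\ge0$ be $\lambda$-integrable. For every $n\geq1$ there is a geodesic triangle $T_n\supset B_n$ whose sides lie on lines with $N\le1/n$. \qed
\end{Lemma}

\section{Minimal energies on tori}\label{s_tori}

Let $\T$ be an oriented $2$-torus, cut into pieces by finitely many disjoint smooth closed curves, with a smooth metric on each closed piece. Choose coordinates $\eta=(b,c)$ on $H^1(\T,\R)$ in which the cup product is $\eta\wedge\eta'=bc'-cb'$. For a fibrewise convex and even function $L\geq0$ on $T^*\T$, put
\[
\bar L(\eta)=\inf\Bigl\{\int_\T L(q)\,\dd A\Bigm|q\in L^2,\ \dd q=0,\ [q]=\eta\Bigr\}.
\]
Call $L$ \emph{regular} if it is smooth over each closed piece and its fibrewise Hessian satisfies $C^{-1}\le D^2L\le C$. In this case there is a unique minimiser $q_\eta$, which is smooth inside the pieces.

\subsection{The twistor integrand}
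We regularise \eqref{def_j} by $j_\delta(q)=j\bigl(\sqrt{|q|^2+\delta^2}\bigr)$. With $t=|q|$, the radial derivative satisfies $(j_\delta')^2=t^2+1-\delta^2/(t^2+\delta^2)$. Hence
\begin{equation}\label{detj}
\det D^2j_\delta=1+\frac{\delta^2}{(t^2+\delta^2)^2},\qquad\int_{\R^2}(\det D^2j_\delta-1)\,\dd q=\pi .
\end{equation}

\begin{Lemma}\label{lem_iso}
A closed piecewise $C^1$ curve in $\R^2$ that has length $\mathcal L$ in the metric $D^2j_\delta$ encloses a signed Euclidean area of modulus at most $\mathcal L^2$.
\end{Lemma}

\begin{proof}
The function $\rho(t)=(tj_\delta'(t))^{1/2}$ is increasing. By \eqref{detj}, in polar coordinates $(t,\psi)$ the metric is at least $(t/\rho)^2\dd t^2+\rho^2\dd\psi^2$. Let $t_0$ be the minimum of $t$ on the curve. At each point of the curve with $t>0$ we have $\mathcal L\ge\int_{t_0}^ts\,\dd s/\rho(s)\ge(t^2-t_0^2)/(2\rho(t))$. Thus the area $\frac12\oint(t^2-t_0^2)\,\dd\psi$ has modulus at most $\mathcal L\oint\rho\,|\dd\psi|\le\mathcal L^2$.
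\end{proof}

\subsection{Two Monge--Amp\`ere inequalities}
We use the following theorem of Alessandrini and Nesi \cite{AN01}. \emph{Let $S$ be a periodic, bounded measurable, symmetric and uniformly positive matrix on $\R^2$. Suppose that the components of $w\in H^1_{\rm loc}(\R^2,\R^2)$ solve $\operatorname{div}(S\nabla w_i)=0$, and that $w(x)-Px$ is periodic for a matrix $P$ with $\det P>0$. Then $w$ is a homeomorphism and $\det Dw>0$ almost everywhere.}

Where $S$ is smooth, a solution with a critical point is either locally constant or has a (possibly multiple) saddle there \cite{HW53}. Neither is possible for a component of a homeomorphism. So a solution with non-zero periods has no critical points where $S$ is smooth.

\begin{Proposition}\label{prop_MA}
Let $L$ be regular. Then $\bar L$ is $C^2$ and uniformly convex, and the following hold.
\begin{enumerate}[label=\rm(\roman*)]\itemsep=0pt
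\item $\displaystyle\int_{\R^2}(\det D^2\bar L-1)_+\,\dd\eta\le\int_\T\int_{T_y^*\T}(\det D^2L-1)_+\,\dd q\,\dd A$.
\item Let $0\le\varphi\le1$ be supported in pieces on which $L=j_\delta$. Let $\eta_0,\dots,\eta_I=\eta_0$ be successive points on the positively oriented boundary of a rectangle $Q$, including its corners. Then
\[
\int_Q\det D^2\bar L\,\dd\eta\ge\frac12\sum_i\int_\T\varphi\,q_{\eta_i}\wedge q_{\eta_{i+1}}-4\sum_iX_i,
\]
where $X_i=(\nabla\bar L(\eta_{i+1})-\nabla\bar L(\eta_i))\cdot(\eta_{i+1}-\eta_i)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The closed form $q_\eta-q_{\eta'}$ solves a linear divergence equation whose matrix is an average of $D^2L$. Hence $\eta\mapsto q_\eta$ is Lipschitz into $L^2$. Solutions of such equations depend continuously in $L^2$ on the matrix, under bounded convergence in measure. So $\eta\mapsto q_\eta$ is $C^1$, and its partial derivatives $\dot q_1$, $\dot q_2$ solve the equation with matrix $D^2L(q_\eta)$. It follows that $\partial_i\partial_l\bar L=\int D^2L(\dot q_i,\dot q_l)\,\dd A$, which gives the first claim.

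By interior regularity, $\eta\mapsto q_\eta(y)$ is $C^1$ for $y$ inside a piece. The remarks above, applied to $q_\eta-q_{\eta'}$ and to $(\dot q_1,\dot q_2)$, show that this map is injective and has Jacobian $\dot q_1\wedge\dot q_2\ge0$. The forms $\dot p_i=\star(D^2L\,\dot q_i)$ are closed and satisfy $\int\dot q_l\wedge\dot p_i=\partial_i\partial_l\bar L$. Computing their cup product gives
\begin{equation}\label{detformula}
\det D^2\bar L=\int_\T\dot p_1\wedge\dot p_2=\int_\T\det D^2L(q_\eta)\,\dot q_1\wedge\dot q_2,\qquad\text{while}\quad\int_\T\dot q_1\wedge\dot q_2=1 .
\end{equation}
Now (i) follows from the substitution $q=q_\eta(y)$ in each fibre.

For (ii), \eqref{detj} and \eqref{detformula} bound the left-hand side below by the integral of $\varphi(y)$ times the signed area enclosed by the loop $\partial Q\ni\eta\mapsto q_\eta(y)$. Replace the $i$-th arc of this loop by its chord. By Lemma~\ref{lem_iso}, the area changes by at most twice the sum of their squared lengths. Parametrise $[\eta_i,\eta_{i+1}]$ affinely by $s\in[0,1]$. The two squared lengths are at most
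\[
\int_0^1D^2L(\partial_sq,\partial_sq)\,\dd s\qquad\text{and}\qquad\langle\nabla L(q_{\eta_{i+1}})-\nabla L(q_{\eta_i}),q_{\eta_{i+1}}-q_{\eta_i}\rangle .
\]
Both expressions are non-negative on all of $\T$, and both have integral $X_i$.
\end{proof}

\subsection{Partial Legendre transform}
Let $G(b,c)$ be $C^2$, with $G_{cc}>0$ and superlinear growth in $c$, and put $G^\sharp(a,b)=\inf_c(G(b,c)-ac)$. At $a=G_c$ we have $G^\sharp_{aa}=-1/G_{cc}$ and $G^\sharp_{bb}=\det D^2G/G_{cc}$. Hence
\begin{equation}\label{legendre}
\Delta G^\sharp\,\dd a\,\dd b=(\det D^2G-1)\,\dd b\,\dd c .
\end{equation}

\section{The Euclidean model}\label{s_euclid}

From now on we identify $(a,b)\in\R^2$ with $\zeta=\zeta_1+\ii\zeta_2=(a+\ii b)/2\pi$. We also put $\kappa(t)=j(t)-t$. This function is convex and comparable to $\min(t^2,t^3)$.

\subsection{The Euclidean energy}
Define
\[
e(\zeta)=\min_{P\in\R}\Bigl(j\bigl(\sqrt{P^2+\zeta_2^2}\bigr)-\zeta_1P\Bigr)-|\zeta_2|,
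\]
and let $P(\zeta)$ be the minimiser, which is continuous in $\zeta$. For $\zeta_2>0$ write $\sqrt{1-\zeta^2}=\tau-\ii P$ with $\tau>0$. Then $\tau P=\zeta_1\zeta_2$ and $\zeta_1^2+\tau^2=1+P^2+\zeta_2^2$. This says that $(\zeta_1,\tau)$ is the gradient of $j(|\cdot|)$ at $(P,\zeta_2)$. Hence $P=P(\zeta)$ and $\nabla e=(-P,\tau-1)$, so that
\begin{equation}\label{eformula}
e(\zeta)=\Im\int_0^\zeta\bigl(\sqrt{1-z^2}-1\bigr)\dd z\quad(\zeta_2\geq0),\qquad|e(\zeta)|\le|\zeta|^3 .
\end{equation}
For $0<\epsilon<1$, the renormalised energy of the Euclidean sections over $\{r>\epsilon\}$ is
\[
\E_{\rm Eu}(a,b)=4\pi\int_\epsilon^\infty r\,e(\zeta/r)\,\dd r-2\epsilon|b| .
\]
This function is even in $a$ and in $b$. By \eqref{eformula}, it is harmonic for $b>0$ and $C^1$ for $b\ge0$. Since $\int_0^\infty\bigl(\sqrt{(1-r^{-2})_+}-1\bigr)\dd r=-\pi/2$, its normal derivative satisfies
\begin{equation}\label{neumannEu}
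\partial_b^+\E_{\rm Eu}(a,0)=-|a|/2\quad\text{if }|a|\ge2\pi\epsilon,\qquad-\pi\epsilon\le\partial_b^+\E_{\rm Eu}(a,0)\le0\quad\text{otherwise}.
\end{equation}

\subsection{A comparison function}
We will use the Euclidean sections as competitors for $g$ on $B_1$. For given $r$ and $\zeta$, put $\Psi(\rho)=\rho\,j(t_\rho)$, where $t_\rho^2=P(\zeta/r)^2+\zeta_2^2/\rho^2$. For $0\le\epsilon<1$, define
\begin{equation}\label{def_U}
U_\epsilon(\zeta)=2\int_\epsilon^1\!\!\int_0^{2\pi}\bigl(\Psi(J)-\Psi(r)\bigr)\dd\theta\,\dd r+2\int_{r>1}\kappa(|\zeta_2|/J)\,\dd A-4\pi\int_1^\infty r\,e(\zeta/r)\,\dd r .
\end{equation}

\begin{Lemma}\label{lem_U}
The function $U_0$ is continuous, $|U_0|\le C|\zeta|^3$ on $\C$, and $U_\epsilon\to U_0$ locally uniformly as $\epsilon\to0$. If $K(o)>0$, then $U_0(\zeta)<0$ for small real $\zeta\ne0$.
\end{Lemma}

\begin{proof}
The last two terms of \eqref{def_U} are continuous and $O(|\zeta|^3)$, by Lemma~\ref{lem_J} and \eqref{eformula}. In the first term we may assume $t_r>0$. With $P=P(\zeta/r)$ we have
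\[
\Psi'(\rho)=j(t_\rho)-t_\rho j'(t_\rho)+P^2j'(t_\rho)/t_\rho,\qquad|j(t)-tj'(t)|\le t^3/3 .
\]
Minimality of $P$ gives $Pj'(t_r)/t_r=\zeta_1/r$, and hence $t_r\le|\zeta|/r$ and $|P|\le t_r|\zeta|/r$. For $r\le1$ and $\rho$ between $r$ and $J$, the numbers $t_\rho$ and $t_r$ are comparable, so $|\Psi'(\rho)|\le C|\zeta|^3/r^3$. As $|J-r|\le Cr^3$, the first integrand is bounded by $C|\zeta|^3$. This proves the first three claims.

For real $0<\zeta<1$, the last two terms vanish and
\[
U_0(\zeta)=2\int_0^\zeta j\bigl(\sqrt{\zeta^2/r^2-1}\bigr)\bigl(|\partial B_r|-2\pi r\bigr)\dd r .
\]
It remains to recall that $|\partial B_r|=2\pi r-\frac\pi3K(o)r^3+O(r^4)$.
\end{proof}

\section{The Laplacian of the energy. Part 1: Upper bound}\label{s_upper}

In this section and the next, the parallel axiom holds at $o$. We fix $\epsilon\in(0,1)$ so small that $B_\epsilon$ is strictly convex and $|\partial B_\epsilon|<\varrho:=7\epsilon$. We call $\bar B_\epsilon$ the \emph{hole}; the lines that meet it have measure less than $\varrho/2$. For integers $k\ge4$, let $\ell_k$ be the measure of the lines meeting $\bar B_k$, so that $2k\le\ell_k<\infty$.

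\subsection{Closing up the plane}
Fix $k$. Choose a smooth function $0\le m\le1$ of lines that equals $1$ on those meeting $\bar B_k$, has compact support among those meeting $B_{k+1}$, and satisfies
\[
\ell:=\int m\,\dd\lambda\le\ell_k+\epsilon .
\]
By Lemma~\ref{lem_triangles}, some geodesic triangle contains $B_{k+2}$. Every ray issuing from $\bar B_{k+1}$ leaves it transversally to the sides. Rounding the corners in small neighbourhoods, we obtain a smooth disk $\Omega$ whose boundary every such ray meets exactly once, transversally.

Glue $\Omega$ to the complement of the open unit disk in $\R P^2\supset\C$, by the map $y\mapsto{\rm e}^{\ii\theta(y)}$ on $\partial\Omega$. For $\gamma\in\operatorname{supp}m$, continue the chord $\gamma\cap\Omega$ along the straight line through its two endpoints. This gives a family of non-contractible closed curves in a projective plane. Two chords cross if and only if their endpoints are linked, so almost any two of the curves meet exactly once. The form $\vartheta$ extends as a closed form by the Euclidean polar angle. It is positive along each curve that misses $o$, and has integral $1/2$ there.

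Let $\Sigma$ be the double cover of this projective plane, $\iota$ its deck involution, and $\hat\gamma\subset\Sigma$ the closed curve lying over the continuation of $\gamma$. We use $g$ on the two copies $\Omega_\pm$ of $\Omega$ and the round metric elsewhere. As there are no conjugate points, the endpoints of the chord are smooth coordinates for $\gamma$, so $m\lambda$ becomes a smooth density on straight lines. Denote its quotient by the round Liouville measure again by $m$. The function $F(q)=\frac14\int_{S_y\Sigma}|q(v)|\,m\,\dd v$ then satisfies
\begin{equation}\label{croftonF}
\int_VF(q)\,\dd A=\int\Bigl(\int_{\hat\gamma\cap V}|q|\Bigr)m\,\dd\lambda,\qquad V\subset\Sigma,
\end{equation}
where the inner integral is the total variation of $q$ along the curve. Over $\bar B_k$ we have $F(q)=|q|$. In general, $F$ is the support function of a convex set $Y_y\subset T_y\Sigma$, which is an integral of segments and has area $\frac2{16}\iint|v\wedge v'|\,m(v)m(v')\,\dd v\,\dd v'$. Applying \eqref{crossing} on each piece gives
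\begin{equation}\label{volume}
\int_\Sigma|Y_y|\,\dd A=4\ell^2 .
\end{equation}

\subsubsection{The torus}
Let $\A$ be the annulus obtained by removing both copies of $B_\epsilon$ from $\Sigma$. Identifying its two boundary circles by $\iota$ gives a torus $\T$, which we orient like $M$ on $\Omega_+$ and oppositely on $\Omega_-$. Its closed $L^2$-forms are
\[
q=b\vartheta+\dd f,\qquad f\in H^1(\A),\qquad f_+-f_-=c\ \text{ on }\partial B_\epsilon,
\]
where $b,c\in\R$ and $f_\pm$ are the restrictions to $\Omega_\pm$. We have $q\wedge q'=\dd(fq'-bf'\vartheta)$, and so the cup product is $bc'-cb'$.

Let $L_k(q)=j(|q|)$ over the two copies of $B_k\setminus B_\epsilon$, and $L_k=F$ elsewhere. Thus $L_k\ge F$ everywhere. Define
\[
\E_k(a,b)=\inf_c\bigl(\bar L_k(b,c)-ac\bigr)-\ell|b| .
\]
By the symmetries $q\mapsto-q$ and $q\mapsto\iota^*q$, both $\bar L_k$ and $\E_k$ are even in each variable. Moreover, $\E_k$ is concave in $a$ and convex in $b\geq0$, and $\E_k(0,0)=0$.

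\subsection{Estimates that are uniform in $k$}

\begin{Lemma}\label{lem_bounds}
With constants independent of $k$, the following hold.
\begin{enumerate}[label=\rm(\roman*)]\itemsep=0pt
\item $\bar L_k(b,c)-\ell|b|$ is bounded on compact sets, and $\E_k\le\E_{\rm Eu}+U_\epsilon$.
\item $\bar L_k(0,c)\ge2\ell_l|c|-C_l$ for $4\le l\le k$.
\item $\bar L_k(b,c)\ge\ell|b|+\bar L_k(0,|c|-|b|/2)$ for $|c|\ge|b|/2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) If $\gamma$ misses the hole, then $\oint_{\hat\gamma}q=b$. So \eqref{croftonF} gives $\bar L_k\ge(\ell-\varrho/2)|b|$. For upper bounds, take $f_\pm=\pm\int_r^1P\,\dd r$ for $r\le1$ and $f=0$ elsewhere, so that $c=2\int_\epsilon^1P\,\dd r$. Since $\int_\Sigma F(\vartheta)\,\dd A=\ell$ and $\int_{B_1}|\vartheta|\,\dd A=1$, the energy outside the two unit balls is at most
\[
(\ell-2)|b|+2\int_{r>1}\kappa(|\zeta_2|/J)\,\dd A .
\]
A constant $P$ now gives the first claim. The choice $P=P(\zeta/r)$ gives the second, because $r\,e(\zeta/r)=\Psi(r)-\zeta_1P-|\zeta_2|$.

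(ii) By density, we may take $f$ to be Lipschitz here and in (iii). Let $\bar f_\pm$ be the means of $f_\pm$ over $\partial B_\epsilon$, which differ by $c$. If $\gamma$ meets $\bar B_l$, then $\hat\gamma\cap\A$ contains two arcs with disjoint interiors that join the two copies of $\partial B_l$. The variation of $f$ along them is at least
\[
2|c|-2\sum_{y\in\gamma\cap\partial B_l}\sum_\pm|f_\pm(y)-\bar f_\pm| .
\]
By \eqref{croftonF}, Crofton's formula and the trace inequality, $\int F(\dd f)\,\dd A\ge2\ell_l|c|-C_l\sum_\pm\|\dd f_\pm\|_{L^2(B_l\setminus B_\epsilon)}$. Up to a constant, the last term is absorbed by the integral of $L_k-F=\kappa(|\dd f|)$ over the copies of $B_l\setminus B_\epsilon$.

(iii) Let $c\ge b/2>0$. Put $v=f-f\circ\iota$ and $V=\{|v|<b/2\}$. Then $V$ is $\iota$-invariant, $\dd v=q-\iota^*q$, and $v=\pm c$ on the two components of $\partial\A$. The differential of $\frac12\operatorname{sgn}(v)(|v|-b/2)_+$ has class $(0,c-b/2)$. It vanishes on $V$ and equals $\frac12(q-\iota^*q)$ almost everywhere else. By convexity and symmetry,
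\[
\int_{\A\setminus V}L_k(q)\,\dd A\ge\bar L_k(0,c-b/2).
\]
In view of \eqref{croftonF}, it remains to show that $\int_{\hat\gamma\cap V}|q|\ge b$ for almost every $\gamma$. If $\hat\gamma\subset V$, this follows from $\oint_{\hat\gamma}q=b$. Otherwise, since $v$ is odd under $\iota$, the set $\hat\gamma\cap\A$ is a union of two arcs along each of which $v$ crosses $(-b/2,b/2)$. This includes the case that $\gamma$ meets the hole. Hence $2b\le\int_{\hat\gamma\cap V}|\dd v|\le2\int_{\hat\gamma\cap V}|q|$.
\end{proof}

\begin{Lemma}\label{lem_neumann}
On the strip $|a|<2\ell_k$, the function $\E_k$ is finite and
\begin{equation}\label{neumann}
\E_k(a,b)\ge\E_k(a,0)-\tfrac12\max(|a|,\varrho)\,|b| .
\end{equation}
\end{Lemma}

\begin{proof}
Finiteness follows from Lemma~\ref{lem_bounds}. Let $a_0$ be the right derivative of $\bar L_k(0,\cdot)$ at $0$. A radial function supported close to one copy of $\partial B_\epsilon$ shows that $a_0\le\varrho$. For $a_0<a<2\ell_k$, the infimum defining $\E_k(a,0)$ is attained at some $c_0>0$. Near $(0,c_0)$, Lemma~\ref{lem_bounds}\,(iii) gives
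\[
\bar L_k(b,c)-ac\ge\E_k(a,0)\pm(\ell-a/2)b,
\]
with equality at $(0,c_0)$. By convexity this holds everywhere, so $\E_k(a,b)\ge\E_k(a,0)-a|b|/2$. The same follows at $a=a_0$ by continuity. For $|a|\le a_0$ we have $\E_k(a,0)=0$, and \eqref{neumann} follows from evenness and concavity in $a$.
\end{proof}

\subsection{Counting the degenerate mass}

\begin{Proposition}\label{prop_upper}
On the strip $|a|<2\ell_k$, the distribution $\Delta(\E_k-\E_{\rm Eu})$ is bounded above by a positive measure of total mass at most $\varrho^2+4\epsilon^2$.
\end{Proposition}

\begin{proof}
Define a regular integrand $L_{k,\delta}$ by replacing $j$ with $j_\delta$ and $F$ with $F_\delta+\delta^2|q|^2$, where
\[
F_\delta(q)=\frac14\int_{S_y\Sigma}\sqrt{q(v)^2+\delta^2}\,m\,\dd v .
\]
As $\delta\downarrow0$, we have $L_{k,\delta}\downarrow L_k$. Hence $\bar L_{k,\delta}\downarrow\bar L_k$ and $\bar L_{k,\delta}^\sharp\downarrow\E_k+\ell|b|$.

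The gradient of the convex function $F_\delta$ takes values in $Y_y$, so $\int\det D^2F_\delta\,\dd q\le|Y_y|$. Since $D^2F_\delta\le C_k/\delta$, adding $\delta^2|q|^2$ increases the determinant by less than $1$ for small $\delta$. Together with \eqref{detj}, this gives $\int(\det D^2L_{k,\delta}-1)_+\,\dd q\le|Y_y|$ on all of $\T$. Proposition~\ref{prop_MA}\,(i), \eqref{legendre} and \eqref{volume} now yield $\int(\Delta\bar L_{k,\delta}^\sharp)_+\le4\ell^2$. In the limit, $\nu=\Delta(\E_k+\ell|b|)$ is a signed Radon measure on the strip, and its positive part $\nu_+$ has mass at most $4\ell^2$.

Testing with $\chi(a)\psi(b/s)$ and letting $s\to0$, we see that the restriction of $\nu$ to the axis $b=0$ has density $2\ell+2\partial_b^+\E_k(a,0)$. By \eqref{neumann}, $\nu_+$ therefore dominates the positive measure $\nu_0$ on the axis with density $2\ell-\max(|a|,\varrho)$. The mass of $\nu_0$ on the strip is
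\[
4\ell^2-4(\ell-\ell_k)^2-\varrho^2 .
\]
By \eqref{neumannEu}, we have $\Delta(\E_{\rm Eu}+\ell|b|)\ge\nu_0$. Thus $\Delta(\E_k-\E_{\rm Eu})\le\nu_+-\nu_0$, which has the required mass.
\end{proof}

\section{The Laplacian of the energy. Part 2: Lower bound}\label{s_lower}

We now let $k\to\infty$. By Lemma~\ref{lem_bounds}, the functions $\E_k$ are uniformly bounded on each compact set for large $k$. By their concavity and convexity properties and \eqref{neumann}, they are also uniformly Lipschitz there. Along a subsequence we thus have locally uniform limits
\[
\E_k\to\E\quad\text{on }\R^2,\qquad\bar L_k-\ell b\to G\quad\text{on }\{b>0\}.
\]
By Lemma~\ref{lem_bounds}\,(ii) and (iii), the convex function $G$ is superlinear in $c$, locally uniformly in $b$, and $\E=G^\sharp$ for $b>0$. The aim of this section is the following.

\begin{Proposition}\label{prop_lower}
The function $\E$ is subharmonic on $\{b>0\}$.
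\end{Proposition}

\subsection{Limits of minimisers}
Choose $\delta_k>0$ such that $\bar L_{k,\delta_k}\le\bar L_k+1/k$ for $|\eta|\le k$. Fix a finite set of classes in $\{b>0\}$. For each of them, let $q_k=b\vartheta+\dd f_k$ be the minimiser for $L_{k,\delta_k}$, where $f_{k,+}$ has mean zero on $\partial B_\epsilon$. We suppress the class from the notation, and we take all subsequences simultaneously for the finite set.

If $\gamma$ misses the hole, the total variation of $q_k$ along $\hat\gamma$ is $b$ plus twice its negative variation. The $L_k$-energy of $q_k$ is at most $\ell b+C$. Hence, by \eqref{croftonF}, each of the following is bounded independently of $k$:
\begin{enumerate}[label=(\alph*)]\itemsep=0pt
\item the integral of the negative variation over the lines that meet $\bar B_k$ and miss the hole;
\item the integral of the total variation over the lines that meet the hole;
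\item the integral of $\kappa(|q_k|)$ over the two copies of $B_k\setminus B_\epsilon$.
\end{enumerate}
By \eqref{santalo}, twice the negative variation has density $|q_k|-q_k(\partial_\theta)/J$ with respect to $\dd A$. On both sheets we therefore have
\begin{equation}\label{energy}
\int_{B_k\setminus B_\epsilon}\bigl(\kappa(|q_k|)+|q_k|-q_k(\partial_\theta)/J\bigr)\dd A\le C .
\end{equation}

Put $w_k^\pm=b\theta/2\pi+f_{k,\pm}$, regarded as functions of $r\in(\epsilon,k)$ and $\theta\in\R$. They are smooth, satisfy the maximum principle and have locally bounded Dirichlet integrals, so they are locally equicontinuous by the Courant--Lebesgue lemma. A subsequence converges to $w^\pm=b\theta/2\pi+f_\pm$, locally uniformly and weakly in $H^1$ on bounded sets.

By convexity, \eqref{energy} holds for $q_\pm=\dd w^\pm$ on all of $M\setminus B_\epsilon$. These forms are tame. Indeed, where $|q|>1$ we have $|q|\le C\kappa(|q|)$. Where $|q|\le1$ we have $|q|^3\le C\kappa(|q|)$, and with $x=|q|-q(\partial_\theta)/J$,
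\[
|q(\partial_r)|^{3/2}\le(2x|q|)^{3/4}\le C(x+|q|^3).
\]

For $\gamma$ missing the hole, sum the negative variations of $q_k$ along $\hat\gamma$ over the finite set of classes, and let $N(\gamma)$ be the lower limit of this sum. Put $N=0$ on the other lines. By (a) and Fatou's lemma, $N$ is integrable. If $\gamma$ misses the hole, then $w^\pm$ has negative variation at most $N(\gamma)$ and total variation at most $b+2N(\gamma)$ along $\gamma$.

Let $T_n$ be the triangles of Lemma~\ref{lem_triangles}, and let $W_n^\pm(\theta)$ be the restriction of $w^\pm$ to $\partial T_n$. Over a period, it increases by $b$ and has negative variation at most $3/n$. These functions are locally uniformly bounded, as one sees by following a fixed line that misses the hole and has $N<\infty$. By Helly's theorem, a subsequence converges pointwise to non-decreasing functions $W^\pm$.

\subsection{Boundary values at infinity}

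\begin{Lemma}\label{lem_continuous}
The functions $W^\pm$ are continuous, and hence $W_n^\pm\to W^\pm$ uniformly.
\end{Lemma}

\begin{proof}
We drop the sign and suppose that $W$ jumps at $\xi_0$. We first find an almost radial level curve of $w$ that runs into the jump, and then a beam that starts on this curve.

Fix a non-degenerate compact interval $I\subset(W(\xi_0-),W(\xi_0+))$; its length is less than $b$. Orient the level curves of $w_k$ in the strip $1\le r\le k-1$ so that $w_k$ increases to their left. By the coarea formula and \eqref{energy}, the total excess of $\{w_k=t\}$ has bounded integral over $t\in I$. Choose $t_k\in I$, regular also on the boundary of the strip, for which this excess is at most a constant $E$. The level set separates $\theta\ll0$ from $\theta\gg0$, so it contains an arc that runs from $r=1$ to $r=k-1$. Join its initial point radially to $o$ and apply the Arzel\`a--Ascoli theorem. We obtain $t\in I$ and a $1$-Lipschitz curve $\Gamma\colon[0,\infty)\to M$, with a lift of $\theta$ along it, such that
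\[
\Gamma(0)=o,\qquad r(\Gamma(s))\ge s-E,\qquad w(\Gamma(s))=t\quad\text{for }s\ge1 .
\]

If $y_n\in\Gamma\cap\partial T_n$, then $W_n(\theta(y_n))=t$, and so $\theta(y_n)\to\xi_0$. For $y\in\Gamma$ and large $n$, the segment from $y$ to $y_n$ has excess at most $E$. By Proposition~\ref{prop_axiom}\,(ii), almost every line that misses $R_{\xi_0}$ eventually misses $[o,y_n]$. Thus \eqref{excess} and Fatou's lemma give
\begin{equation}\label{horoball}
2\lambda\{\gamma\mid\gamma\text{ meets }[o,y]\text{ and misses }R_{\xi_0}\}\le E,\qquad y\in\Gamma .
\end{equation}
If $\Gamma$ accumulated at another direction $\xi$, a second use of Fatou's lemma would bound the measure of the lines that meet $R_\xi$ and miss $R_{\xi_0}$. Lemma~\ref{lem_infinite} excludes this, so $\theta(\Gamma(s))\to\xi_0$.

For $\xi_0<\xi_1<\xi_0+\pi/4$, let $H$ be the set of lines that meet $R_{\xi_0}$ and miss $R_{\xi_1}$. All of them meet $\Gamma$. Let $h(s)$ be the measure of those that meet $\Gamma[0,s]$. This function is continuous by Crofton's formula, and unbounded by Lemma~\ref{lem_infinite}. Let $s$ be large. Since $H$ decreases to the empty set as $\xi_1\downarrow\xi_0$, we can choose $\xi_1$ with $h(s)\le1$. Then choose $s'$ with $h(s')=h(s)+1$.

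Consider the lines $\gamma\in H$ that first meet $\Gamma$ at a point $y\in\Gamma(s,s']$, and let $I_\gamma$ be the forward ray from $y$. We estimate its excess by \eqref{excess}, with $y'\to\infty$ along $I_\gamma$. A line that meets both $R_{\xi_0}$ and $R_{\xi_1}$ eventually meets $[o,y']$. Every other line crossing $[o,y]$ is either counted in \eqref{horoball}, or lies in $H$ and meets $\Gamma[0,s']$. The excess is therefore at most $E+4$, and we have an $(E+4,s-E)$-beam.

Along $I_\gamma$, the lifted angle starts close to $\xi_0$ and increases by less than $\pi$, so it tends to a value in $(\xi_0,\xi_1]$. Looking at the points of $I_\gamma\cap\partial T_n$, we see that $w$ has variation at least $W(\xi_0+)-t>0$ on $I_\gamma$. Since $w$ is locally absolutely continuous on almost every line and $\dd w$ is tame, this contradicts Lemma~\ref{lem_beam} for large $s$.
\end{proof}

The next lemma uses that the two ends of a line are antipodal.

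\begin{Lemma}\label{lem_match}
We have $W^+(\xi)=W^-(\xi-\pi)+b/2$ for all $\xi\in\R$.
\end{Lemma}

\begin{proof}
Let $\gamma$ miss the hole, and write it as a graph over $(\xi-\pi,\xi)$. Let $y'$ precede $y$ on $\gamma$, and let $k$ be large. Consider the arc of $\hat\gamma$ that runs forward from $y\in\Omega_\pm$ to $y'\in\Omega_\mp$. The integral of $\dd\theta$ along it is $\pi+\theta(y')-\theta(y)$, so the integral of $q_k$ is $b/2+w_k^\mp(y')-w_k^\pm(y)$. In the limit,
\[
b/2+w^\mp(y')-w^\pm(y)\ge-N(\gamma).
\]
Taking $y,y'\in\partial T_n$ and letting $n\to\infty$ gives $b/2+W^\mp(\xi-\pi)-W^\pm(\xi)\ge-N(\gamma)$. By Lemma~\ref{lem_infinite}, every open interval contains ends of lines that miss the hole and have arbitrarily small $N$. By continuity, $W^\pm(\xi)\le W^\mp(\xi-\pi)+b/2$ for all $\xi$. Using both signs,
\[
W^+(\xi)\le W^-(\xi-\pi)+b/2\le W^+(\xi-2\pi)+b=W^+(\xi).\qedhere
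\]
\end{proof}

\begin{Corollary}[no loss at infinity]\label{cor_cup}
Let $q$, $q'$ be the limit forms for two of the classes $\eta$, $\eta'$, and let $\hat T_n$ be the union of the two oppositely oriented copies of $T_n\setminus B_\epsilon$. Then $\int_{\hat T_n}q\wedge q'\to\eta\wedge\eta'$.
\end{Corollary}

\begin{proof}
The functions $f_\pm$, $f_\pm'$ lie in $H^1$, are continuous near $\partial T_n$, and have bounded variation on it. So Stokes' theorem applies, with Stieltjes integrals, and gives
\[
\int_{\hat T_n}q\wedge q'=bc'-cb'+\sum_\pm\pm\oint_{\partial T_n}\bigl(f_\pm\,q'_\pm-bf'_\pm\vartheta\bigr).
\]
Put $\Phi^\pm=W^\pm-b\theta/2\pi$, and likewise for the second class. By uniform convergence and the bound on the variations, the two boundary integrals tend to $\int_0^{2\pi}\bigl(\Phi^\pm\,\dd W'^{\pm}-b\Phi'^{\pm}\vartheta\bigr)$. By Lemma~\ref{lem_match}, the two integrands differ by a rotation through $\pi$, so these limits cancel.
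\end{proof}

\subsection{Proof of Proposition~\ref{prop_lower}}
Let $Q\subset\{b>0\}$ be a compact rectangle, and subdivide its sides by points $\eta_i$ into steps of length at most $h$. Apply Proposition~\ref{prop_MA}\,(ii) to $L_{k,\delta_k}$. As $\varphi$ we take, on both sheets, a smooth compactly supported function on $M$ that equals $1$ near the hole.

The convex functions $\bar L_{k,\delta_k}-\ell b$ converge to $G$, so their gradients are uniformly bounded on $Q$. Telescoping along each side gives $\sum_iX_i\le C_Qh$. Their Monge--Amp\`ere measures converge weakly to the measure $\mathrm{MA}(G)$; see \cite{Fig17}. Moreover, wedge products of closed forms converge as distributions under weak $L^2$-convergence. With $q_i$ the limit form for $\eta_i$, we obtain
\[
\mathrm{MA}(G)(Q)\ge\frac12\sum_i\int\varphi\,q_i\wedge q_{i+1}-4C_Qh .
\]
Let $\varphi$ tend to the indicator function of $T_n$, and then let $n\to\infty$. By Corollary~\ref{cor_cup}, the first term tends to $\frac12\sum_i\eta_i\wedge\eta_{i+1}=|Q|$. As $h$ is arbitrary, $\mathrm{MA}(G)(Q)\ge|Q|$.

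The pointwise Hessian of $G$ therefore has determinant at least $1$ almost everywhere. The distributional Hessian dominates the pointwise one, and $\sqrt{\det}$ is concave and monotone on non-negative matrices. So the mollifications of $G$ also satisfy $\det D^2\ge1$. By \eqref{legendre}, their partial Legendre transforms are subharmonic, and these converge locally uniformly to $G^\sharp=\E$. \qed

\section{Proofs of Theorems \ref{thm_sign} and \ref{thm_main}}\label{s_proofs}

\subsection{Proof of Theorem~\ref{thm_sign}}
For each small $\epsilon>0$, with $\E$ as in Section~\ref{s_lower} and $\varrho=7\epsilon$, put
\[
u_\epsilon=\E-\E_{\rm Eu}+\Pi_\epsilon,\qquad\Pi_\epsilon(a,b)=\frac{\varrho}{2\pi}\int_{-2\varrho}^{2\varrho}\log|a+\ii b-t|\,\dd t .
\]
The potential $\Pi_\epsilon$ tends to zero locally uniformly as $\epsilon\to0$. It increases with $|b|$, and $\partial_b^+\Pi_\epsilon(a,0)=\varrho/2$ for $|a|\le\varrho$.

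The function $u_\epsilon$ is continuous and even in each variable. By Proposition~\ref{prop_lower}, it is subharmonic off the axis $b=0$. By \eqref{neumannEu} and the limit of \eqref{neumann}, we have $\partial_b^+u_\epsilon\ge0$ on the axis. For $s>0$, the difference of $u_\epsilon+s|b|$ and a harmonic function therefore has no local maximum on the axis. Hence $u_\epsilon+s|b|$ is subharmonic on $\C$, and so is $u_\epsilon$. By Proposition~\ref{prop_upper} and Lemma~\ref{lem_bounds}\,(i),
\[
\int_\C\Delta u_\epsilon\le5\varrho^2+4\epsilon^2,\qquad u_\epsilon\le U_\epsilon+\Pi_\epsilon,\qquad u_\epsilon(0)=\Pi_\epsilon(0).
\]

By compactness of subharmonic functions, $u_\epsilon$ converges in $L^1_{\rm loc}$ along a sequence $\epsilon\to0$. The limit $u$ is harmonic and even. It satisfies $u(0)\ge0$ by the sub-mean value property, and $u\le U_0\le C|\zeta|^3$ by Lemma~\ref{lem_U}. By Liouville's theorem, $u$ is a polynomial of degree at most $3$. Being even, it has the form $u(0)+\Re(\omega\zeta^2)$ with $\omega\in\C$. The upper bound near $\zeta=0$ now forces $u(0)=0$ and $\omega=0$.

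Thus $U_0\ge0$ everywhere, and Lemma~\ref{lem_U} gives $K(o)\le0$. \qed

\subsection{Proofs of Theorem~\ref{thm_main} and Corollary~\ref{cor_main}}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Clearly (i) implies (iv). By Proposition~\ref{prop_axiom}, (iv) implies (iii) and (iii) implies (ii). Assume (ii). Then $K\le0$ everywhere, by Theorem~\ref{thm_sign}. Suppose that $K(o)<0$, and let $\gamma$ be a line that misses $o$. By the Gauss--Bonnet formula, the triangle $D_s$ with vertices $o$, $\gamma(-s)$ and $\gamma(s)$ has angle at most $\pi+\int_{D_1}K\,\dd A$ at $o$, for all $s\ge1$. Hence $\Theta(\gamma)<\pi$, which contradicts the axiom at $o$. So $K\equiv0$, and (i) follows because $M$ is complete and simply connected.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_main}]
By Theorem~\ref{thm_main} the axiom fails at $o$, so some line $\gamma$ has $\Theta(\gamma)<\pi$. The lines through $o$ that miss $\gamma$ then fill an interval of directions of length $\pi-\Theta(\gamma)$.
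\end{proof}

\begin{thebibliography}{99}\itemsep=0pt

\bibitem{AN01} Alessandrini G., Nesi V., Univalent $\sigma$-harmonic mappings, \emph{Arch. Ration. Mech. Anal.} \textbf{158} (2001), 155--171.

\bibitem{BE13} Bangert V., Emmerich P., Area growth and rigidity of surfaces without conjugate points, \emph{J.~Differential Geom.} \textbf{94} (2013), 367--385.

\bibitem{BMP26} Bohr J., Monard F., Paternain G.P., Local and global blow downs of transport twistor space, \emph{SIGMA} \textbf{22} (2026), 045, arXiv:2403.05985.

\bibitem{BP23} Bohr J., Paternain G.P., The transport Oka--Grauert principle for simple surfaces, \emph{J.~\'Ec. polytech. Math.} \textbf{10} (2023), 727--769.

\bibitem{BP26} Bohr J., Paternain G.P., Zoll magnetic structures and ruled surfaces, arXiv:2606.25173.

\bibitem{BI95} Burago D., Ivanov S., On asymptotic volume of tori, \emph{Geom. Funct. Anal.} \textbf{5} (1995), 800--808.

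\bibitem{BK91} Burns K., Knieper G., Rigidity of surfaces with no conjugate points, \emph{J.~Differential Geom.} \textbf{34} (1991), 623--650.

\bibitem{BM21} Burns K., Matveev V.S., Open problems and questions about geodesics, \emph{Ergodic Theory Dynam. Systems} \textbf{41} (2021), 641--684, arXiv:1308.5417.

\bibitem{Bus76} Busemann H., Problem IV: Desarguesian spaces, in Mathematical Developments Arising from Hilbert Problems, \emph{Proc. Sympos. Pure Math.}, Vol.~28, Amer. Math. Soc., 1976.

\bibitem{Fig17} Figalli A., The Monge--Amp\`ere equation and its applications, European Mathematical Society, 2017.

\bibitem{GGS} Ge J., Guijarro L., Sol\'orzano P., Riemannian rigidity of the parallel postulate in total curvature, available on arXiv.

\bibitem{GG85} Green L., Gulliver R., Planes without conjugate points, \emph{J.~Differential Geom.} \textbf{22} (1985), 43--47.

\bibitem{HW53} Hartman P., Wintner A., On the local behavior of solutions of non-parabolic partial differential equations, \emph{Amer. J. Math.} \textbf{75} (1953), 449--476.

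\bibitem{Hop48} Hopf E., Closed surfaces without conjugate points, \emph{Proc. Nat. Acad. Sci. USA} \textbf{34} (1948), 47--51.

\bibitem{KO07} Kenyon R., Okounkov A., Limit shapes and the complex Burgers equation, \emph{Acta Math.} \textbf{199} (2007), 263--302.

\bibitem{LM02} LeBrun C., Mason L.J., Zoll manifolds and complex surfaces, \emph{J.~Differential Geom.} \textbf{61} (2002), 453--535.

\bibitem{MT03} Magnanini R., Talenti G., On complex-valued solutions to a two-dimensional eikonal equation. II.~Existence theorems, \emph{SIAM J. Math. Anal.} \textbf{34} (2003), 805--835.

\bibitem{San76} Santal\'o L.A., Integral geometry and geometric probability, Addison-Wesley, 1976.

\end{thebibliography}

\end{document}
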